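\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{identity}[theorem]{Identity}
\newtheorem{property}[theorem]{Property}
\newtheorem{formula}[theorem]{Formula}
\def\P{\mathcal P}
\def\G{\mathcal G}
\def\Fr{\mathrm{Fr}}
\def\pf{\noindent{\bf Proof.}\quad}
\def\epf{\hfill$\square$\medskip}

\begin{document}

\title[$k$-Schur functions and a twisted affine Grassmannian]
{Graded $k$-Schur functions, their duals, and a Frobenius twist of the affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $k$-Schur functions $s^{(k)}_\lambda[X;t]$ are Schubert classes whenever $t$ is a prime power. The underlying space is a twist of the affine Grassmannian in which the loop variable becomes a Frobenius-semilinear operator. We compute the classes of the opposite Schubert conditions and obtain a closed formula, valid for all $t$, for the dual basis. We identify the vertex operators indexed by $k$-rectangles with convolution, and the power of $t$ in the rectangle theorem of Lapointe and Morse with a degree of inseparability. Finally, we deduce log-concavity theorems for $k$-Schur functions and for the numbers of subgroups of a finite abelian $p$-group.
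\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ denote the ring of symmetric functions in $x_1,x_2,\ldots$. Much of the importance of the Schur functions $s_\lambda[X]$ comes from the fact that they represent the Schubert varieties of a Grassmannian. The $k$-Schur functions $s^{(k)}_\lambda[X;t]$ were introduced in \cite{LLM,LM1,LM2} to take the place of the Schur functions in the space $\Lambda^{(k)}_t$ spanned by the Hall-Littlewood polynomials $H_\lambda[X;t]$ with $\lambda_1\le k$. The aim was to understand the Macdonald polynomials through the expansion
\begin{equation}\label{mac}
H_\mu[X;q,t]=\sum_\nu K^{(k)}_{\nu\mu}(q,t)\,s^{(k)}_\nu[X;t]\,,\qquad \mu_1\le k\,.
\end{equation}
It is thus natural to ask which varieties the $k$-Schur functions represent.

For $t=1$ the answer is a theorem of Lam \cite{La}: they are the Schubert classes in the homology of the affine Grassmannian of $SL_{k+1}$. The parameter $t$, on which \eqref{mac} depends, has no place in that theorem. Blasiak, Morse, Pun and Summers \cite{B1,B2} later proved that several definitions of $s^{(k)}_\lambda[X;t]$ agree with a raising operator formula, as conjectured in part by Chen and Haiman \cite{Ch}. This exhibits the $k$-Schur functions as graded Euler characteristics, and Kato \cite{Ka} has realized them as characters of graded modules. The description by Schubert classes, however, has remained confined to $t=1$; see \cite[Table 1]{B2}.

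Here we extend it to $t\neq1$ by interpreting $t$ as the degree of a Frobenius map. Let $K$ be an algebraically closed field of characteristic $p$, let $\tau$ be a power of $p$, and let $V$ have basis $v_0,v_1,\ldots$. Consider the operator
\begin{equation}
\sigma\Bigl(\sum_j c_jv_j\Bigr)=\sum_{j>k}c_j^{1/\tau}\,v_{j-k-1}\,,
\end{equation}
and let $\G_m$ be the set of $m$-dimensional subspaces of $V$ stable under $\sigma$. These subspaces correspond to lattices of rank $k+1$ over the skew power series ring $K[[\sigma]]$, and for $\tau=1$ the union of the $\G_m$ is the usual affine Grassmannian. We show that $\G_m$ is a union of affine cells, indexed by the $k$-bounded partitions with at most $m$ parts. Our main result, Theorem~\ref{main}, is that the closures $X_\lambda$ of these cells satisfy
\begin{equation}\label{intromain}
[X_\lambda]=s^{(k)}_\lambda[X;\tau]\,.
\end{equation}
Thus the Schur coefficients of a $k$-Schur function at $t=\tau$ are intersection numbers, and $k$-Schur positivity at $t=\tau$ means being the class of an effective cycle. Since $\tau$ takes infinitely many values, the geometry determines $s^{(k)}_\lambda[X;t]$ as a polynomial in $t$.

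The opposite Schubert conditions then give the dual basis. We find, for all $t$, that the coefficient of $s^{(k)}_\nu[X;t]$ in an element of $\Lambda^{(k)}_t$ of degree $m$ is its scalar product with
\begin{equation}\label{introdual}
\prod_{i+k+1-\nu_i<j\le m}\bigl(1-tR_{ij}^{-1}\bigr)\,s_\nu[X]\,,
\end{equation}
where the $R_{ij}$ are the raising operators. In particular, this expresses $K^{(k)}_{\nu\mu}(q,t)$ explicitly in terms of the $q,t$-Kostka polynomials.

The geometry also accounts for the rectangle theorem of Lapointe and Morse \cite{LM2}, which states that for $R=(\ell^{k+1-\ell})$ the vertex operator $B_R$ satisfies
\begin{equation}\label{rect}
B_R\,s^{(k)}_\lambda[X;t]=t^{d}\,s^{(k)}_{R\cup\lambda}[X;t]\,,\qquad d=\sum_i\max(\lambda_i-\ell,0)\,.
\end{equation}
We prove that $B_R$ is convolution with a Grassmannian, and that the convolution of $X_\lambda$ maps onto $X_{R\cup\lambda}$ by a purely inseparable morphism of degree $\tau^d$.

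Finally, the varieties involved are irreducible, and this yields inequalities. The monomial coefficients of $s^{(k)}_\lambda[X;\tau]$ are log-concave. Moreover, if $a_j$ is the number of subgroups of order $p^j$ in a finite abelian $p$-group, then
\begin{equation}
a_j^2\ge a_{j-1}\,a_{j+1}\,,
\end{equation}
which strengthens the unimodality of this sequence proved by Butler \cite{Bu1}.

Our resolutions of the $X_\lambda$ are modeled on those of Kempf and Laksov \cite{KL}, and the proof of \eqref{intromain} depends on the formula of \cite{B1,B2}. Frobenius-twisted incidence conditions go back to Deligne and Lusztig \cite{DL}, and their classes, which are polynomials in $\tau$, have been computed in other settings \cite{EG,Ki}. A related one-parameter deformation of the affine root system of type $A$ was studied algebraically by Elias \cite{El}. The passage from irreducibility to log-concavity follows \cite{BH,HM}. We should also say what is not proved. The positivity statements below concern values at prime powers, which is weaker than positivity of coefficients, and we do not realize the Macdonald polynomials themselves as cycle classes.

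\section{Definitions}

\subsection{Partitions}
We fix $k\ge1$ and put $n=k+1$. Let $\P^m_{\le k}$ be the set of partitions with at most $m$ parts, none larger than $k$, padded with zeros to have $m$ entries. For $\lambda\in\P^m_{\le k}$, let
\begin{equation}
\rho_i(\lambda)=\min(i+k+1-\lambda_i,\ m+1)\,,\qquad 1\le i\le m\,.
\end{equation}
Then $i<\rho_i(\lambda)$, and the sequence $\rho(\lambda)$ is weakly increasing.

A set $J=\{j_1>\cdots>j_m\}$ of nonnegative integers is \emph{closed} if $j\in J$ and $j\ge n$ imply $j-n\in J$. Equivalently, the partition with parts $j_i-(m-i)$ is an $n$-core. To such a set we associate
\begin{equation}\label{bij}
\lambda_i=\#\{h\ge0:\ h\notin J,\ j_i-n<h<j_i\}\,,
\end{equation}
the number of cells of hook-length at most $k$ in row $i$ of the core. By \cite{LM3}, this is a bijection from closed sets of size $m$ to $\P^m_{\le k}$. We denote by $J_\lambda$ the set corresponding to $\lambda$.

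\begin{property}\label{rho}
Let $J_\lambda=\{j_1>\cdots>j_m\}$ and $\rho=\rho(\lambda)$. If $j_i\ge n$, then $\rho_i=i+n-\lambda_i\le m$ and $j_{\rho_i}=j_i-n$. If $j_i<n$, then $\rho_i=m+1$ and $j_i=\lambda_i+m-i$. In both cases, $\lambda_i+\rho_i-i=\min(j_i+1,n)$.
\end{property}
\pf If $j_i\ge n$, then $j_i-n=j_r$ for some $r$. Of the $k$ integers strictly between $j_r$ and $j_i$, exactly $r-i-1$ belong to $J_\lambda$ and $\lambda_i$ do not. Hence $r=i+n-\lambda_i$. If $j_i<n$, then \eqref{bij} gives $\lambda_i=j_i-(m-i)$, so that $i+n-\lambda_i=m+n-j_i>m$.\epf

Containment of $n$-cores is the Bruhat order on affine Grassmannian permutations, and $|\lambda|$ is the length of the permutation corresponding to $\lambda$. We use this in the following form.

\begin{property}[\cite{Las,LM3}]\label{bruhat}
If $\lambda,\nu\in\P^m_{\le k}$ satisfy $|\lambda|=|\nu|$ and $|J_\lambda\cap[0,s]|\le|J_\nu\cap[0,s]|$ for all $s$, then $\lambda=\nu$.
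\end{property}

\subsection{Symmetric functions}
We follow \cite{Ma}, and write $\langle\,,\rangle$ for the scalar product in which the Schur functions are orthonormal. For $\gamma\in\mathbb Z^m$, let $s_\gamma=\det(h_{\gamma_i+j-i})$. The raising operator $R_{ij}$ acts on the index $\gamma$ by adding 1 to $\gamma_i$ and subtracting 1 from $\gamma_j$. Given a weakly increasing sequence $\rho$ with $i<\rho_i\le m+1$, the associated \emph{Catalan function} is
\begin{equation}
C_{\rho,\gamma}[X;t]=\prod_{i=1}^m\ \prod_{j=\rho_i}^m(1-tR_{ij})^{-1}\,s_\gamma[X]\,.
\end{equation}
Since $\langle h_\gamma,g\rangle$ is the coefficient of $y^\gamma$ in $g(y_1,\ldots,y_m)$, we have for all $g\in\Lambda$
\begin{equation}\label{pair}
\langle C_{\rho,\gamma},g\rangle=[y^\gamma]\ g(y_1,\ldots,y_m)\prod_{i=1}^m\frac{\prod_{j>i}(1-y_j/y_i)}{\prod_{j\ge\rho_i}(1-t\,y_j/y_i)}\,.
\end{equation}
Here and below, fractions are expanded in powers of $y_j/y_i$ with $i<j$.

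When $\rho_i=i+1$ and $\gamma=\mu$ is a partition, $C_{\rho,\gamma}$ is the Hall-Littlewood polynomial $H_\mu[X;t]$. It is proved in \cite{B1,B2} that the $k$-Schur functions of \cite{LM1,LM2} are given by
\begin{equation}\label{kschur}
s^{(k)}_\lambda[X;t]=C_{\rho(\lambda),\lambda}[X;t]\,,\qquad\lambda\in\P^m_{\le k}\,.
\end{equation}
They form a basis of $\Lambda^{(k)}_t$. They are unitriangular in the Schur basis, and so remain independent when $t$ is specialized.

The vertex operators are defined \cite{SZ}, for $a\in\mathbb Z$ and $\gamma\in\mathbb Z^r$, by
\begin{equation}\label{vertex}
B_a=\sum_{i\ge0}h_{i+a}[X]\,h_i[X(t-1)]^\perp\,,\qquad
B_\gamma=\prod_{i<j}(1-tR_{ij})\,B_{\gamma_1}\cdots B_{\gamma_r}\,,
\end{equation}
where $R_{ij}$ now acts on the indices in the product of operators.

\subsection{Cycles}
Let $K$ be an algebraically closed field, and let $\tau$ be either 1 or a power of the characteristic of $K$. Varieties over $K$ are irreducible, and we use \cite{Fu} for intersection theory.

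Let $V$ have basis $v_0,v_1,\ldots$, and let $V_a$ be the span of $v_0,\ldots,v_{a-1}$. Let $\varphi:V\to V$ raise every coordinate to the power $\tau$, let $S$ be the linear map $v_j\mapsto v_{j+n}$, and put $\psi=S\varphi$. With $\sigma$ as in the introduction, we have
\begin{equation}
V=V_n\oplus\psi V\,,\qquad\ker\sigma=V_n\,,\qquad\sigma\psi=1\,.
\end{equation}
The \emph{degree} of a nonzero vector is the largest index in its support. The set of degrees of the vectors in a subspace $T$ is denoted $J(T)$; it has $\dim T$ elements. The subspaces with a given $J(T)$ form an ordinary Schubert cell.

Let $T$ be a subbundle of a trivial bundle $V_N$ on a variety $Z$. Let $\Fr$ be the absolute Frobenius of $Z$ that raises functions to the power $\tau$. Then $\Fr^*T$ is the subbundle $\varphi T$ of $V_N$, and it is isomorphic to the subbundle $\psi T$ of $V_{N+n}$. Since $\Fr^*L=L^{\otimes\tau}$ for a line bundle $L$,
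\begin{equation}\label{roots}
\text{the Chern roots of $\varphi T$ and of $\psi T$ are $\tau$ times those of $T$.}
\end{equation}

For $g\in\Lambda$ and a vector bundle $E$, let $g(E)$ be $g$ evaluated at the Chern roots of $E$. If $Z$ is projective, the \emph{class} of $(Z,T)$ is the symmetric function $\chi(Z,T)$ of degree $\dim Z$ defined by
\begin{equation}
\langle\chi(Z,T),g\rangle=\int_Z g(T^*)\,.
\end{equation}
For a subvariety $Z$ of a Grassmannian with its tautological bundle we write $\chi(Z)$, and we extend $\chi$ linearly to cycles. This is the usual homology class, with each ordinary Schubert variety replaced by its Schur function. If $\pi:Z\to\mathrm{Gr}(m,V_N)$ is the morphism defined by $T$, then $\chi(Z,T)=\chi(\pi_*[Z])$.

\section{Schubert varieties and $k$-Schur functions}

A subspace $T$ is stable under $\sigma$ exactly when $T\subseteq V_n\oplus\psi T$. In that case $J(T)$ is closed, and hence $T\subseteq V_{nm}$, where $m=\dim T$.

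\begin{definition}
Let $\G_m$ be the closed subset of $\mathrm{Gr}(m,V_{nm})$ defined by the condition $T\subseteq V_n\oplus\psi T$, with its reduced structure. For $\lambda\in\P^m_{\le k}$, let
\begin{equation}
\Omega_\lambda=\{T\in\G_m:\ J(T)=J_\lambda\}\,.
\end{equation}
The closure $X_\lambda$ of $\Omega_\lambda$ is called a twisted Schubert variety.
\end{definition}

Thus $\G_m$ is the disjoint union of the $\Omega_\lambda$. Shifting all indices by one and adjoining $v_0$ embeds $\G_m$ in $\G_{m+1}$ without changing $\lambda$ or $\chi$. The union of the $\G_m$ is the twisted affine Grassmannian. Our main result describes its Schubert classes.

\begin{theorem}\label{main}
For $\lambda\in\P^m_{\le k}$, the cell $\Omega_\lambda$ is an affine space of dimension $|\lambda|$, and
\begin{equation}
\chi(X_\lambda)=s^{(k)}_\lambda[X;\tau]\,.
\end{equation}
The $[X_\lambda]$ form a $\mathbb Z$-basis of the Chow group $A_*(\G_m)$, which $\chi$ therefore identifies with the $\mathbb Z$-span of these $k$-Schur functions.
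\end{theorem}

For example, when $k=1$ and $\lambda=(1,1)$, we have $J_\lambda=\{3,1\}$. The cell $\Omega_\lambda$ consists of the planes spanned by
\begin{equation}
v_1+a\,v_0\qquad\text{and}\qquad v_3+a^\tau v_2+b\,v_0\,,\qquad a,b\in K\,,
\end{equation}
and its closure has class $s_{11}+\tau s_2$.

We first give some consequences, and postpone the proof of the theorem to the end of the section.

\subsection{Orbits and positivity}
For $N\ge nm$, let $\mathcal B$ be the group of invertible linear maps of $V_N$ that preserve degrees and commute with $\sigma$. It consists of the invertible upper triangular matrices satisfying $g_{i+n,j+n}=g_{ij}^{\,\tau}$. Such a matrix is freely determined by its first $n$ rows, so $\mathcal B$ is a connected solvable algebraic group. It acts on $\G_m$.

\begin{property}\label{orbits}
The orbits of $\mathcal B$ on $\G_m$ are the $\Omega_\lambda$.
\end{property}
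\pf Each $\Omega_\lambda$ is stable. Let $T\in\Omega_\lambda$. In each residue class modulo $n$ that meets $J_\lambda$, take the largest element $j$ of $J_\lambda$ and a vector $u_j\in T$ of degree $j$. Define the remaining vectors in that class by $u_{j-an}=\sigma^au_j$ and $u_{j+an}=\psi^au_j$. In the other classes, put $u_j=v_j$. Then $u_j$ has degree $j$ and $\sigma u_{j+n}=u_j$ for all $j$. Hence $v_j\mapsto u_j$ defines an element of $\mathcal B$, and it sends the span of the $v_j$ with $j\in J_\lambda$ to $T$.\epf

\begin{corollary}\label{effective}
A symmetric function is the class of an effective cycle on $\G_m$ if and only if it is a nonnegative integer combination of the $s^{(k)}_\lambda[X;\tau]$ with $\lambda\in\P^m_{\le k}$.
\end{corollary}
\pf Let $Y$ be a subvariety of $\G_m$. By Borel's fixed point theorem, the closure of the $\mathcal B$-orbit of $Y$ in the Hilbert scheme contains a $\mathcal B$-stable subscheme $Y_0$. Intersection numbers are constant in flat families, so the cycle of top-dimensional components of $Y_0$ has class $\chi(Y)$. These components are $\mathcal B$-stable, and are therefore twisted Schubert varieties by Property~\ref{orbits}. Theorem~\ref{main} now gives one implication, and also its converse.\epf

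One instance is a branching rule that changes $t$ as well as $k$.

\begin{corollary}
For $r\ge1$, the function $s^{(k)}_\lambda[X;\tau]$ is a nonnegative integer combination of the functions $s^{(rk+r-1)}_\mu[X;\tau^r]$.
\end{corollary}
\pf A subspace stable under $\sigma$ is stable under $\sigma^r$, and $\sigma^r$ is the operator attached to $rn$ and $\tau^r$. Apply Corollary~\ref{effective} to $X_\lambda$ in this larger Grassmannian.\epf

\noindent For example,
\begin{equation*}
s^{(1)}_{1111}[X;t]=s^{(3)}_{1111}[X;t^2]+(t+t^3)\,s^{(3)}_{211}[X;t^2]+(t^2+t^4)\,s^{(3)}_{22}[X;t^2]+t^4\,s^{(3)}_{31}[X;t^2]\,.
\end{equation*}

\subsection{Proof of Theorem~\ref{main}}
We use a tower of projective bundles whose class is a Catalan function.

\begin{lemma}\label{tower}
Let $\rho$ be weakly increasing with $i<\rho_i\le m+1$, and let $\gamma\in\mathbb Z^m_{\ge0}$. Suppose that the numbers $a_i=\gamma_i+\rho_i-i$ satisfy $n\ge a_1\ge\cdots\ge a_m$. Let $Z$ be the set of flags $T_1\supset\cdots\supset T_m\supset T_{m+1}=0$ with $\dim T_i=m+1-i$ and
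\begin{equation}
T_i\subseteq W_i:=V_{a_i}\oplus\psi T_{\rho_i}\,,\qquad 1\le i\le m\,.
\end{equation}
Then $Z$ is an iterated projective bundle of dimension $|\gamma|$, the subspace $T_1$ belongs to $\G_m$, and
\begin{equation}
\chi(Z,T_1)=C_{\rho,\gamma}[X;\tau]\,.
\end{equation}
\end{lemma}
\pf Suppose that $T_m,\ldots,T_{i+1}$ have been chosen. They determine $W_i$, since $\rho_i>i$. The inequalities on $a$ and $\rho$ give $T_{i+1}\subseteq W_{i+1}\subseteq W_i$ when $i<m$. Hence $E_i=W_i/T_{i+1}$ is a vector bundle of rank
\begin{equation}
a_i+(m+1-\rho_i)-(m-i)=\gamma_i+1\,,
\end{equation}
and choosing $T_i$ amounts to choosing a line in $E_i$. This proves the first claim. The second follows from $T_1\subseteq W_1\subseteq V_n\oplus\psi T_1$.

Let $y_i=c_1\bigl((T_i/T_{i+1})^*\bigr)$, so that $y_1,\ldots,y_m$ are the Chern roots of $T_1^*$. By \eqref{roots}, the Chern polynomial of $E_i$ is
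\begin{equation}
c(E_i;u)=\frac{\prod_{j\ge\rho_i}(1-\tau y_ju)}{\prod_{j>i}(1-y_ju)}\,.
\end{equation}
By Formula~\ref{grass} with $r=1$, pushing a polynomial in $y_i,\ldots,y_m$ forward along $\mathbb P(E_i)$ amounts to multiplying it by $c(E_i;1/y_i)^{-1}$ and taking the coefficient of $y_i^{\gamma_i}$. The result is a polynomial in $y_{i+1},\ldots,y_m$. Doing this for $i=1,\ldots,m$ in turn, we obtain
\begin{equation}
\int_Zg(T_1^*)=[y^\gamma]\ g(y_1,\ldots,y_m)\prod_{i=1}^m\frac{\prod_{j>i}(1-y_j/y_i)}{\prod_{j\ge\rho_i}(1-\tau\,y_j/y_i)}\,,
\end{equation}
which is \eqref{pair} at $t=\tau$.\epf

By Property~\ref{rho}, the lemma applies to $\rho=\rho(\lambda)$ and $\gamma=\lambda$, with $a_i=\min(j_i+1,n)$. Let $Z_\lambda$ be the resulting tower, and let $\pi:Z_\lambda\to\G_m$ send a flag to $T_1$.

\begin{lemma}\label{resolution}
The open set $Z_\lambda^\circ=\pi^{-1}(\Omega_\lambda)$ of $Z_\lambda$ is an affine space of dimension $|\lambda|$, and $\pi$ maps it isomorphically onto $\Omega_\lambda$. Moreover, $T_i\subseteq V_{j_i+1}$ at every point of $Z_\lambda$.
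\end{lemma}
\pf We show that $W_i\subseteq V_{j_i+1}$ by descending induction. If $j_i<n$, then $W_i=V_{j_i+1}$. If $j_i\ge n$, then $W_i=V_n\oplus\psi T_{\rho_i}$, and the claim follows from $j_{\rho_i}=j_i-n$.

Consequently, $J(T_1)=J_\lambda$ if and only if $T_i\not\subseteq V_{j_i}$ for all $i$, and in that case $T_i=T_1\cap V_{j_i+1}$. This describes $Z_\lambda^\circ$ as an open set. When $T_m,\ldots,T_{i+1}$ satisfy the open condition, $W_i$ contains a vector of degree $j_i$. The allowed choices for $T_i$ then form the complement of a hyperplane in $\mathbb P(E_i)$. Thus $Z_\lambda^\circ$ is an iterated affine bundle with fibers of dimensions $\lambda_m,\ldots,\lambda_1$. Affine bundles over an affine space are trivial, so $Z_\lambda^\circ$ is an affine space.

Conversely, let $T\in\Omega_\lambda$ and put $T_i=T\cap V_{j_i+1}$. If $j_i<n$, then clearly $T_i\subseteq W_i$. If $j_i\ge n$, then $\sigma T_i\subseteq T\cap V_{j_i-n+1}=T_{\rho_i}$, and again $T_i\subseteq W_i$. Hence $\pi(Z^\circ_\lambda)=\Omega_\lambda$. Finally, $T\mapsto(T\cap V_{j_i+1})_i$ is a morphism from the ordinary Schubert cell of $J_\lambda$ to the flag variety. Its restriction to the reduced scheme $\Omega_\lambda$ factors through $Z^\circ_\lambda$ and is inverse to $\pi$.\epf

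\noindent{\bf Proof of Theorem~\ref{main}.}\quad
By Lemma~\ref{resolution}, $\Omega_\lambda$ is an affine space of dimension $|\lambda|$, and $\pi$ is a birational morphism from $Z_\lambda$ onto $X_\lambda$. Therefore $\pi_*[Z_\lambda]=[X_\lambda]$, and Lemma~\ref{tower} together with \eqref{kschur} gives $\chi(X_\lambda)=s^{(k)}_\lambda[X;\tau]$.

For each $c$, the union of the cells with $j_1+\cdots+j_m\le c$ is closed. The cells thus form a cellular decomposition, and their closures generate $A_*(\G_m)$ by \cite[Example 1.9.1]{Fu}. They are independent because their images under $\chi$ are.\epf

\section{Dual $k$-Schur functions}

For $\nu\in\P^m_{\le k}$, define
\begin{equation}\label{defF}
F_\nu[X;t]=\prod_{i=1}^m\ \prod_{j=\rho_i(\nu)+1}^m\bigl(1-tR_{ij}^{-1}\bigr)\,s_\nu[X]\,.
\end{equation}
This is the finite sum \eqref{introdual}. It depends on $k$ and $m$, which we omit from the notation.

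\begin{theorem}\label{dual}
For $\lambda,\nu\in\P^m_{\le k}$ and an indeterminate $t$,
\begin{equation}
\bigl\langle s^{(k)}_\lambda[X;t],\,F_\nu[X;t]\bigr\rangle=\delta_{\lambda\nu}\,.
\end{equation}
\end{theorem}

Every partition of $m$ has at most $m$ parts, so the theorem computes all $k$-Schur coefficients in degree $m$. In particular, let $K_{\gamma\mu}(q,t)=\langle H_\mu[X;q,t],s_\gamma\rangle$ for $\gamma\in\mathbb Z^m$, and let $\epsilon_i$ be the $i$th unit vector.

\begin{corollary}
If $\mu$ and $\nu$ are $k$-bounded partitions of $m$, then
\begin{equation}
K^{(k)}_{\nu\mu}(q,t)=\sum_A(-t)^{|A|}\,K_{\nu_A,\mu}(q,t)\,,\qquad \nu_A=\nu-\sum_{(i,j)\in A}(\epsilon_i-\epsilon_j)\,,
\end{equation}
where $A$ runs over the sets of pairs $(i,j)$ with $i+k+1-\nu_i<j\le m$.
\end{corollary}

For example, when $k=2$ and $m=4$, we find $F_{1111}=s_{1111}$, $F_{211}=s_{211}-ts_{1111}$ and $F_{22}=s_{22}-t^2s_{1111}$.

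To prove the theorem, we show that $F_\nu[X;\tau]$ is the class of a degeneracy locus. Let $Z$ be a smooth projective variety carrying a bundle $E$ of rank $m$, a map of bundles $\theta:\Fr^*E\to E$, and sections $f_0,\ldots,f_k$ of $E$. Extend the sequence of sections by
\begin{equation}
f_{s+n}=\theta(\Fr^*f_s)\,.
\end{equation}
Write $J_\nu=\{j_1>\cdots>j_m\}$. For $s\ge0$, let $\iota(s)$ be the least $i$ with $j_i\le s$, or $m+1$ if there is none. Let $\varpi:\mathrm{Fl}(E)\to Z$ be the bundle of complete flags $E=U_1\supset\cdots\supset U_m\supset U_{m+1}=0$. Note that $U_{\iota(s)}$ has rank $|J_\nu\cap[0,s]|$.

\begin{lemma}\label{euler}
There is a bundle $\mathcal N$ of rank $|\nu|+\binom m2$ on $\mathrm{Fl}(E)$, with a section whose zero scheme $D$ is defined by
\begin{equation}\label{conds}
f_s\in U_{\iota(s)}\quad(0\le s<n)\,,\qquad\theta(\Fr^*U_i)\subseteq U_{\iota(j_i+n)}\quad(1\le i\le m)\,.
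\end{equation}
On $D$ we have $f_s\in U_{\iota(s)}$ for all $s\ge0$. Moreover, $\varpi_*c_{\mathrm{top}}(\mathcal N)=F_\nu(E)$ at $t=\tau$.
\end{lemma}
\pf Let $\mathcal H\subseteq\mathrm{Hom}(\Fr^*E,E)$ be the subbundle of maps sending each $\Fr^*U_i$ into $U_{\iota(j_i+n)}$. Put
\begin{equation}
\mathcal N=\bigoplus_{s=0}^{k}E/U_{\iota(s)}\ \oplus\ \mathrm{Hom}(\Fr^*E,E)/\mathcal H\,,
\end{equation}
with the section $(f_0,\ldots,f_k,\theta)$. Its zero scheme is given by \eqref{conds}.

Suppose that $f_s\in U_i$ on $D$, where $i=\iota(s)$. If $i=m+1$, then $f_{s+n}=0$. Otherwise $j_i\le s$, and $f_{s+n}\in U_{\iota(j_i+n)}\subseteq U_{\iota(s+n)}$. The second claim follows by induction.

Let $y_i=c_1(U_i/U_{i+1})$, and note that $i<\iota(s)$ if and only if $j_i>s$. The first summands of $\mathcal N$ thus contribute the Chern root $y_i$ exactly $\min(j_i,n)$ times. The last summand contributes $y_i-\tau y_j$ whenever the $i$th element of $J_\nu$ exceeds the $j$th by more than $n$. By Property~\ref{rho}, this happens exactly when $j>\rho_i(\nu)$. The same property shows that the number of roots attached in this way to the index $i$ is $\nu_i+m-i$. Hence, with $\delta=(m-1,\ldots,1,0)$,
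\begin{equation}
c_{\mathrm{top}}(\mathcal N)=y^{\nu+\delta}\prod_{i=1}^m\ \prod_{j=\rho_i(\nu)+1}^m(1-\tau\,y_j/y_i)\,,
\end{equation}
and the right side is a polynomial. This gives the rank of $\mathcal N$, and Formula~\ref{flag} gives the pushforward.\epf

\noindent{\bf Proof of Theorem~\ref{dual}.}\quad
We may assume $|\lambda|=|\nu|$. The scalar product is a polynomial in $t$, so it suffices to compute it when $t=\tau$ is a prime power.

Take $Z=Z_\lambda$, $T=T_1$ and $E=T^*$. The inclusion $T\subseteq V_n\oplus\psi T$ gives a projection $T\to\psi T\cong\Fr^*T$. Let $\theta$ be its transpose, and let $f_s$ be the restriction to $T$ of the $s$th coordinate on $V$. Then $f_{s+n}=\theta(\Fr^*f_s)$ for all $s$. By Lemmas~\ref{tower} and \ref{euler},
\begin{equation}\label{integral}
\bigl\langle s^{(k)}_\lambda[X;\tau],F_\nu[X;\tau]\bigr\rangle=\int_{\mathrm{Fl}(E)}c_{\mathrm{top}}(\mathcal N)\,,
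\end{equation}
and the rank of $\mathcal N$ equals the dimension of $\mathrm{Fl}(E)$.

Consider a point of $D$. The coordinates $f_0,\ldots,f_s$ have no common zero on $T\cap V_{s+1}$ other than $0$. Using Lemma~\ref{resolution} for the first inequality and Lemma~\ref{euler} for the last, we get
\begin{equation}\label{chain}
|J_\lambda\cap[0,s]|\le\dim(T\cap V_{s+1})\le\dim\mathrm{span}(f_0,\ldots,f_s)\le|J_\nu\cap[0,s]|\,.
\end{equation}
By Property~\ref{bruhat}, $D$ is empty unless $\lambda=\nu$. Thus \eqref{integral} vanishes when $\lambda\ne\nu$.

Let $\lambda=\nu$ and $J=J_\nu$. Then equality holds throughout \eqref{chain}, so $D$ lies over $Z^\circ_\lambda$. By Lemma~\ref{resolution}, $Z^\circ_\lambda$ is a closed subscheme of the ordinary Schubert cell of $J$. The coordinates $c_{ih}$ on that cell are defined by giving $T$ the basis
\begin{equation}
v_{j_i}+\sum_{h\notin J,\ h<j_i}c_{ih}\,v_h\,,\qquad 1\le i\le m\,.
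\end{equation}
The dual basis of $E$ is $f_{j_1},\ldots,f_{j_m}$, and for $h\notin J$ we have $f_h=\sum_{j_i>h}c_{ih}f_{j_i}$.

On the scheme $D$, the sections $f_{j_i},\ldots,f_{j_m}$ lie in $U_i$, and therefore span it. The condition $f_h\in U_{\iota(h)}$ then puts $f_h$ in the span of the $f_j$ with $j\in J$ and $j<h$. This forces every $c_{ih}$ to vanish on $D$. Hence $D$ is contained in a single reduced point. That point does satisfy \eqref{conds}, because $f_h=0$ there for all $h\notin J$. So the section of $\mathcal N$ has one zero, which is simple, and \eqref{integral} equals 1.\epf

\section{Vertex operators and $k$-rectangles}

Fix $1\le\ell\le k$, and put $r=k+1-\ell$ and $R=(\ell^{\,r})$. On $\G_m$, the quotient $Q=(V_n\oplus\psi T)/T$ is a vector bundle of rank $n$. For a subvariety $Y$ of $\G_m$, we call the Grassmann bundle of $r$-planes in $Q|_Y$ the \emph{convolution} $Y^R$. Thus
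\begin{equation}
Y^R=\{(T,T'):\ T\in Y,\ \ T\subset T'\subset V_n\oplus\psi T,\ \ \dim T'=m+r\}\,.
\end{equation}
Since $\sigma T'\subseteq T\subset T'$, the subspace $T'$ belongs to $\G_{m+r}$.

\begin{identity}\label{conv}
For every subvariety $Y$ of $\G_m$, we have $\chi(Y^R,T')=B_R\,\chi(Y)$ at $t=\tau$.
\end{identity}
\pf Let $y_1,\ldots,y_m$ and $z_1,\ldots,z_r$ be the Chern roots of $T^*$ and $(T'/T)^*$. By \eqref{roots}, $c(Q;u)=\prod_a(1-\tau y_au)/(1-y_au)$. Since $n-r=\ell$, Formula~\ref{grass} gives
\begin{equation}
\int_{Y^R}g(T'^{\,*})=\int_Y\ [z^R]\ g(y,z)\prod_{i<j}(1-z_j/z_i)\prod_{i,a}\frac{1-y_a/z_i}{1-\tau\,y_a/z_i}\,.
\end{equation}
By Formula~\ref{adjoint}, the right side is $\langle B_R\,\chi(Y),g\rangle$.\epf

We can now read the exponent in \eqref{rect} from the geometry.

\begin{theorem}
For $\lambda\in\P^m_{\le k}$, the map $(T,T')\mapsto T'$ sends $X_\lambda^R$ onto $X_{R\cup\lambda}$. It is injective on a dense open set, and it is purely inseparable of degree $\tau^d$, where $d=\sum_i\max(\lambda_i-\ell,0)$.
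\end{theorem}
\pf The map is $\mathcal B$-equivariant, so its image is closed, irreducible and $\mathcal B$-stable. By Property~\ref{orbits}, the image is some $X_\mu$. By Identity~\ref{conv}, Theorem~\ref{main} and the theorem \eqref{rect} of \cite{LM2}, the pushforward of $[X^R_\lambda]$ has class $\tau^ds^{(k)}_{R\cup\lambda}[X;\tau]$. Hence the map is generically finite, $\mu=R\cup\lambda$, and the degree is $\tau^d$. It remains to prove injectivity on a dense open set, since this implies that the map is purely inseparable.

Let $J=J_\lambda$, and let $G$ consist of the least nonnegative integer outside $J$ in each residue class modulo $n$. For $T\in\Omega_\lambda$, the set of degrees of $V_n\oplus\psi T$ is $J\cup G$. Let $G'$ be the set of the $r$ largest elements of $G$, and let $b=\min G'$. The pairs with $T\in\Omega_\lambda$ and $J(T')=J\cup G'$ form a dense open set. We claim that on this set
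\begin{equation}\label{recover}
T=\sigma T'+(T'\cap V_b)\,.
\end{equation}
We have $\sigma T'\subseteq T$, and $T'\cap V_b=T\cap V_b$ by comparing dimensions. So the right side is contained in $T$, and it contains vectors of all degrees $j\in J$ with $j<b$. If $j\in J$ and $j>b$, then the element of $G$ congruent to $j$ exceeds $j$, and so lies in $G'$. Therefore $j+n\in J\cup G'$, and $\sigma T'$ contains a vector of degree $j$. This proves \eqref{recover}, which recovers $T$ from $T'$.\epf

\section{Log-concavity}

For a symmetric function $f$, write $f(x_1,\ldots,x_N)=\sum_\alpha a_\alpha x^\alpha$. We call $f$ \emph{log-concave} if, for every $N$, the polynomial $\sum_\alpha a_\alpha x^\alpha/\alpha!$ is Lorentzian in the sense of \cite{BH}. By \cite[Proposition 4.4]{BH}, this implies
\begin{equation}\label{lc}
a_\alpha^2\ \ge\ a_{\alpha+\epsilon_i-\epsilon_j}\,a_{\alpha-\epsilon_i+\epsilon_j}\qquad\text{for all $\alpha,i,j$.}
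\end{equation}
For a partition $\mu$, put $b(\mu)=\sum_i(i-1)\mu_i$ and $\widetilde H_\mu[X;t]=t^{b(\mu)}H_\mu[X;1/t]$.

\begin{theorem}\label{logc}
If $\tau$ is 1 or a prime power, then $s^{(k)}_\lambda[X;\tau]$, $H_\mu[X;\tau]$ and $\widetilde H_\mu[X;\tau]$ are log-concave.
\end{theorem}

The coefficient of $x^\alpha$ in $\widetilde H_\mu[X;p]$ counts the chains of subgroups, with successive indices $p^{\alpha_1},p^{\alpha_2},\ldots$, running from the trivial subgroup to the whole of an abelian $p$-group of type $\mu$ \cite{Bu2}. Taking $N=2$ in \eqref{lc} gives the following.

\begin{corollary}
If $a_j$ is the number of subgroups of order $p^j$ in a finite abelian $p$-group, then $a_j^2\ge a_{j-1}a_{j+1}$ for all $j$.
\end{corollary}

For the proof of the theorem we need a second tower, in which the Frobenius twist is moved to the other side of the incidence condition.

\begin{lemma}\label{cotower}
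Let $\mu\in\P^m_{\le k}$. Let $Z$ be the set of sequences of subspaces $U_1,\ldots,U_m$ and $U_{m+1}=0$ of $V$, with $\dim U_i=m+1-i$ and
\begin{equation}
\varphi U_{i+1}\subset U_i\subseteq V_{\mu_i+1}\oplus SU_{i+1}\,.
\end{equation}
Then $Z$ is an iterated projective bundle, and $\chi(Z,U_1)=\widetilde H_\mu[X;\tau]$.
\end{lemma}
\pf For $i<m$, we have
\begin{equation}
\varphi U_{i+1}\subseteq V_{\mu_{i+1}+1}\oplus S\varphi U_{i+2}\subseteq V_{\mu_i+1}\oplus SU_{i+1}\,.
\end{equation}
So choosing $U_i$ amounts to choosing a line in the bundle $(V_{\mu_i+1}\oplus SU_{i+1})/\varphi U_{i+1}$, which has rank $\mu_i+1$. Let $z_i=c_1\bigl((U_i/\varphi U_{i+1})^*\bigr)$. By \eqref{roots}, the Chern roots of $U_i^*$ are the $\tau^{j-i}z_j$ with $j\ge i$. As in Lemma~\ref{tower},
\begin{equation}
\int_Zg(U_1^*)=[z^\mu]\ g(z_1,\tau z_2,\ldots,\tau^{m-1}z_m)\prod_{i<j}\frac{1-\tau^{j-i}z_j/z_i}{1-\tau^{j-i-1}z_j/z_i}\,.
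\end{equation}
Substitute $y_j=\tau^{j-1}z_j$, so that $y^\mu=\tau^{b(\mu)}z^\mu$. The right side becomes $\tau^{b(\mu)}$ times \eqref{pair}, with $\rho_i=i+1$, $\gamma=\mu$ and $t=1/\tau$.\epf

\noindent{\bf Proof of Theorem~\ref{logc}.}\quad
For the Hall-Littlewood polynomials, choose $k\ge\mu_1$. By Lemmas~\ref{tower} and \ref{cotower}, each of the three functions is $\chi(Z,T)$ for a projective variety $Z$ and a subbundle $T$, of some rank $m\geq 1$, of a trivial bundle.

Let $P$ be the fiber product over $Z$ of $N$ copies of $\mathbb P(T)$. It is a projective variety, and its $N$ tautological hyperplane classes $\xi_i$ are nef because $T^*$ is globally generated. The pushforward of $\xi_i^{m-1+a}$ along the $i$th copy of $\mathbb P(T)$ is $h_a(T^*)$. Hence
\begin{equation}
\int_P\prod_i\xi_i^{m-1+\alpha_i}=\langle\chi(Z,T),h_\alpha\rangle=a_\alpha\,,
\end{equation}
and the integral is zero if some $\alpha_i$ is negative. The volume polynomial $\int_P(\sum x_i\xi_i)^{\dim P}$ is Lorentzian by \cite[Theorem 4.6]{BH}, which holds over any algebraically closed field. Partial derivatives of Lorentzian polynomials are Lorentzian. Applying $\prod_i(\partial/\partial x_i)^{m-1}$ gives $(\dim P)!\sum_\alpha a_\alpha x^\alpha/\alpha!$.\epf

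\section{Appendix}

We collect three standard formulas in the form used above. We write $c(E;u)=\sum_ic_i(E)u^i$.

\begin{formula}\label{grass}
Let $E$ be a bundle of rank $a$, and let $\varpi$ be the projection from the bundle of $r$-planes in $E$. Let $z_1,\ldots,z_r$ be the Chern roots of the dual of the tautological subbundle. For a symmetric polynomial $G$ with coefficients pulled back from the base,
\begin{equation}
\varpi_*G(z)=[z_1^{a-r}\cdots z_r^{a-r}]\ G(z)\prod_{i<j}(1-z_j/z_i)\prod_i c(E;1/z_i)^{-1}\,.
\end{equation}
\end{formula}
\pf For $r=1$, this says that the Segre class is the inverse of the Chern class \cite[\S3.1--3.2]{Fu}. In general, pass to the bundle of flags $L_1\subset\cdots\subset L_r\subseteq E$ with $\dim L_i=i$, and let $z_i$ be the first Chern class of $(L_{r+1-i}/L_{r-i})^*$. The class $\prod z_i^{i-1}$ pushes forward to 1 on the Grassmann bundle. So $\varpi_*G$ is the pushforward to the base of $G\prod z_i^{i-1}$. The flag bundle is a tower of the projective bundles $\mathbb P(E/L_{r-i})$, where $E/L_{r-i}$ has rank $a-r+i$ and Chern polynomial $c(E;u)/\prod_{j>i}(1-z_ju)$. Applying the case $r=1$ for $i=1,\ldots,r$ gives the formula.\epf

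\begin{formula}[{\cite[\S4.1]{FP}}]\label{flag}
Let $\varpi$ be the projection from the bundle of complete flags $E=U_1\supset\cdots\supset U_m$ in a bundle $E$ of rank $m$, and let $y_i=c_1(U_i/U_{i+1})$. If $\alpha+\delta$ has nonnegative entries, then
\begin{equation}
\varpi_*\,y^{\alpha+\delta}=s_\alpha(E)\,.
\end{equation}
\end{formula}

\begin{formula}\label{adjoint}
For $\gamma\in\mathbb Z^r$ and $f,g\in\Lambda$,
\begin{equation}
\langle B_\gamma f,g\rangle=[z^\gamma]\ \Bigl\langle f,\ g[X+z_1+\cdots+z_r]\prod_{i<j}(1-z_j/z_i)\prod_{i,a}\frac{1-x_a/z_i}{1-t\,x_a/z_i}\Bigr\rangle\,.
\end{equation}
\end{formula}
\pf We have $\sum_bz^bh_b^\perp g=g[X+z]$ and $\sum_bu^bh_b[X(t-1)]=\prod_a(1-x_au)/(1-tx_au)$. Taking adjoints in \eqref{vertex} therefore gives the case $r=1$. Applying this case $r$ times gives the stated formula for $B_{\gamma_1}\cdots B_{\gamma_r}$, with the extra factor $\prod_{i<j}(1-tz_j/z_i)^{-1}$. The raising operators in \eqref{vertex} cancel this factor.\epf

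\end{document}
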